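\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\cR}{\mathcal R}
\newcommand{\iR}{\hat{\mathcal R}}
\newcommand{\ellhat}{\hat\ell}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Asymptotic enumeration of reduced words and involution words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Marberg and Pawlowski showed that the longest signed permutation has as many
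involution words as the longest permutation has reduced words. We prove that, on
the exponential scale, this coincidence extends to every signed involution. A single
continuous function on permutons determines, up to a factor $e^{o(n^2)}$, the number
of reduced words of every permutation and signed permutation, and the number of
involution words of every involution and signed involution. We prove a similar
theorem for principal specializations of Schubert polynomials. It follows that
$n^{-2}\log\max_{w\in S_n}\mathfrak S_w(1,\dots,1)$ converges, which answers a
question of Stanley.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a Coxeter system $(W,S)$ with length function $\ell$, and write $\cR(w)$ for the
set of reduced words of $w\in W$. The \emph{Demazure product} is the associative
operation $\circ$ on $W$ for which $w\circ s$ is the longer of $w$ and $ws$ when
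$s\in S$. If $z=z^{-1}$, then an \emph{involution word} for $z$ is a shortest sequence
$(r_1,\dots,r_k)$ in $S$ such that
$z=r_k\circ\dots\circ r_1\circ r_1\circ\dots\circ r_k$.
We write $\iR(z)$ for the set of these words and $\ellhat(z)$ for their length.

We consider two families of groups. The first is $S_n$, generated by $s_i=(i,i+1)$.
The second is the group $C_n$ of signed permutations, which we realize as the
centralizer of $i\mapsto 2n+1-i$ in $S_{2n}$. Its simple generators are $t_0=s_n$ and
$t_i=s_{n-i}s_{n+i}$ for $0<i<n$.

For the longest elements $w_n^A\in S_{n+1}$ and $w_n^C\in C_n$, all of these words have
been counted exactly. Stanley \cite{Sta84} and Haiman \cite{Hai} found the number of
reduced words, and Hamaker, Marberg, and Pawlowski \cite{HMP} found $|\iR(w_n^A)|$.
Marberg and Pawlowski \cite{MP} completed the list with the identity
\begin{equation}\label{mp-eq}
|\iR(w_n^C)|=|\cR(w_n^A)|.
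\end{equation}
Their proof depends on the special structure of the atoms of $w_n^C$. Our main result
gives asymptotics for all four counts for \emph{arbitrary} elements, and shows that
\eqref{mp-eq} reflects a general law.

A \emph{permuton} is a probability measure on $[0,1]^2$ with uniform marginals.
Permutons form a compact space in the weak topology. The permuton $\mu_w$ of
$w\in S_m$ spreads mass $1/m$ uniformly over each of the squares
$[\frac{i-1}m,\frac im]\times[\frac{w(i)-1}m,\frac{w(i)}m]$. This defines $\mu_w$ for
$w\in C_n\subset S_{2n}$ as well.

\begin{theorem}\label{main-thm}
There is a continuous function $\Psi$ on the space of permutons such that the following
hold as $n\to\infty$, with error terms that are uniform in $w$ and $z$.
\begin{enumerate}
\item[(a)] If $w\in S_n$ then $\log|\cR(w)|=\ell(w)\log n+n^2\,\Psi(\mu_w)+o(n^2)$.
\item[(b)] If $z=z^{-1}\in S_n$ then
$\log|\iR(z)|=\ellhat(z)\log n+\frac12n^2\,\Psi(\mu_z)+o(n^2)$.
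\item[(c)] If $w\in C_n$ then $\log|\cR(w)|=\ell(w)\log n+2n^2\,\Psi(\mu_w)+o(n^2)$.
\item[(d)] If $z=z^{-1}\in C_n$ then
$\log|\iR(z)|=\ellhat(z)\log n+n^2\,\Psi(\mu_z)+o(n^2)$.
\end{enumerate}
In (c) and (d), words and lengths refer to the generators of $C_n$.
\end{theorem}

Comparing (a) with (d) gives the promised extension of \eqref{mp-eq}.

\begin{corollary}
Suppose $z_n\in C_n$ are involutions and $w_n\in S_n$ are permutations whose permutons
have the same limit. Then
$|\iR(z_n)|/|\cR(w_n)|=n^{\ellhat(z_n)-\ell(w_n)}\,e^{o(n^2)}$.
\end{corollary}

\begin{example}
The permutons of the longest elements converge to the uniform measure on a diagonal of
the square. Stanley's formula shows that $\Psi=\frac14-\log2$ there. Parts (b), (c),
and (d) then recover the asymptotics of the formulas in \cite{HMP}, \cite{Hai}, and
\cite{MP}.
\end{example}

We deduce part (a) from a theorem about the principal specializations
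$\Upsilon_w=\mathfrak S_w(1,\dots,1)$ of Schubert polynomials.

\begin{theorem}\label{schub-thm}
There is a continuous function $\Phi$ on the space of permutons such that
$\log\Upsilon_w=n^2\,\Phi(\mu_w)+o(n^2)$ uniformly for $w\in S_n$.
\end{theorem}

Stanley \cite{Sta17} showed that $\log\max_{w\in S_n}\Upsilon_w$ has order $n^2$ and
asked whether its ratio to $n^2$ converges. Since $|S_n|=e^{o(n^2)}$, the next statement
is immediate from Theorem~\ref{schub-thm}.

\begin{corollary}\label{stanley-cor}
It holds that
$\displaystyle\lim_{n\to\infty}\frac1{n^2}\log\max_{w\in S_n}\Upsilon_w
=\lim_{n\to\infty}\frac1{n^2}\log\sum_{w\in S_n}\Upsilon_w=\max\Phi$.
\end{corollary}

To our knowledge, such limits were previously known only for special families. The
hook-length formula handles reduced words of vexillary permutations \cite{Sta84}.
Reduced words of $321$-avoiding permutations correspond to standard skew tableaux
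\cite{BJS}, whose asymptotics were found by Morales, Pak, and Tassy \cite{MPT}.
Morales, Pak, and Panova \cite{MPP} answered Stanley's question for layered
permutations, and Morales, Panova, Petrov, and Yeliussizov \cite{MPPY} answered its
analogue for Grothendieck polynomials. Anderson, Panova, and Petrov \cite{APP} have
recently studied the original question experimentally.

The proofs have two parts. In Section~\ref{rescale-sect} we build large pipe dreams by
repeating pieces of small ones, in the spirit of the work of Cohn, Kenyon, and Propp on
tilings \cite{CKP}. Being reduced is not a local condition, so the pieces do not fit
together exactly. We show that they do not need to: it is enough to control the longest
antidiagonals. (For other uses of the Demazure product in the setting of permutons, see
\cite{Def,PT}.)

Parts (b)--(d) of Theorem~\ref{main-thm} lie deeper. They say that imposing a reflection
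symmetry on a wiring diagram leaves half of its entropy, and so they rule out symmetry
breaking. In Section~\ref{hybrid-sect} we prove an inequality which implies that pieces
of different typical pipe dreams for the same permutation are almost compatible. It
comes from the Brunn--Minkowski inequality, applied to the coordinate ring of a
Kazhdan--Lusztig variety. In Section~\ref{fold-sect} we apply it to a pipe dream and its
mirror images.

\section{Preliminaries}

Let $[m]=\{1,\dots,m\}$. We write $\varphi(\eps)$ for a nonnegative quantity that tends
to $0$ with $\eps$ and may change from line to line. For example,
$\log\sum_{j\le\eps m}\binom mj\le\varphi(\eps)m$.

\subsection{Rank functions}

For $w\in S_m$ and $0\le p,q\le m$ let $r_w(p,q)=|\{i\in[p]:w(i)\le q\}|$. In Bruhat order,
$v\le w$ if and only if $r_v\ge r_w$. The \emph{Demazure product of a word} is the
$\circ$-product of its letters, and a word has a subword in $\cR(w)$ if and only if this
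product is at least $w$. The inclusion $C_n\subset S_{2n}$ preserves $\le$ and $\circ$.
All reduced words for $w\in C_n$ contain the same number $\ell_0\le n$ of letters $t_0$,
and the length of $w$ in $S_{2n}$ is $2\ell(w)-\ell_0$. See \cite{BB} for these facts.

If $z$ is an involution in $S_n$ or $C_n$ then $0\le2\ellhat(z)-\ell(z)\le n$. If $y\le z$
are involutions, then every word in $\iR(z)$ has a subword in $\iR(y)$ \cite{Hul,RS}.
We also use the following formula of Tiskin \cite{Tis}; see \cite[Theorem A]{Pfl}:
\begin{equation}\label{tiskin-eq}
r_{u\circ v}(p,q)=\max_{0\le k\le m}\big(r_v(p,k)+r_u(k,q)-k\big)\qquad\text{for }u,v\in S_m.
\end{equation}

\begin{lemma}\label{many-lem}
If $v$ belongs to $S_m$ or $C_{m/2}$ then $|\cR(v)|\ge\ell(v)!/m^{\ell(v)}$.
\end{lemma}

\begin{proof}
Both groups have Coxeter number $m$, so the longest element has a reduced word made of $m$
consecutive blocks of commuting letters. Choose a reduced subword for $v$, with $\ell_k$
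letters in block $k$. Permuting letters within blocks gives
$\prod_k\ell_k!\ge\ell(v)!/m^{\ell(v)}$ reduced words.
\end{proof}

\begin{lemma}\label{pad-lem}
Let $W$ be $S_m$ or $C_{m/2}$ and let $0\le s\le m/2$ be an integer. There is an element
$c\in W$ with $\ell(c)\le2sm$ for which the following holds. Let $w\in W$, let
$\mathbf c\in\cR(c)$, and let $\mathbf a$ be a word with Demazure product $y$.
\begin{enumerate}
\item[(a)] If $r_y\le r_w+s$ then $\mathbf{ac}$ has a subword in $\cR(w)$.
\item[(b)] If $w=w^{-1}$ and $r_{y^{-1}\circ y}\le r_w+s$ then $\mathbf{ac}$ has a subword in $\iR(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ exchange $i$ with $m+1-i$ for $i\in[s]$ and fix all other points. Every inversion
involves one of the $2s$ moved points, so $\ell(c)\le2sm$. One checks that
$r_c(p,k)=\max\{0,\min(p,k)-s,p+k-m\}$. By \eqref{tiskin-eq}, any $x\in W$ then has
\[
r_{x\circ c}(p,q)=\max\{0,\ r_x(p,q)-s,\ p+q-m\}.
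\]
Therefore $r_x\le r_w+s$ implies $x\circ c\ge w$. Taking $x=y$ proves (a).

For (b) take $x=y^{-1}\circ y$. The involution $z=(y\circ c)^{-1}\circ(y\circ c)$ satisfies
$z\ge x\circ c\ge w$. Omitting the letters of $\mathbf{ac}$ that have no effect on $z$ leaves
a word in $\iR(z)$, and this has a subword in $\iR(w)$.
\end{proof}

\subsection{Permutons}

Let $F_\mu(x,y)=\mu([0,x]\times[0,y])$, so that $F_{\mu_w}(\frac pm,\frac qm)=\frac1mr_w(p,q)$
for $w\in S_m$. Weak convergence of permutons is the same as uniform convergence of the
functions $F_\mu$. We say that a sequence of permutations \emph{converges to $\mu$} if
their sizes tend to infinity and their permutons converge to $\mu$. Every $\mu$ is the limit
of some sequence $w_m\in S_m$, and $\ell(w_m)/m^2$ then converges to a number
$\mathrm{inv}(\mu)$ depending only on $\mu$ \cite{HKMRS}.

\begin{lemma}\label{unif-lem}
Let $f$ be a real function on $\bigsqcup_mS_m$. Suppose $f$ has a finite limit $\bar f(\mu)$,
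depending only on $\mu$, along every sequence converging to a permuton $\mu$. Then $\bar f$ is
continuous and $\max_{w\in S_m}|f(w)-\bar f(\mu_w)|\to0$.
\end{lemma}

\begin{proof}
If $\mu_k\to\mu$, choose $w_k$ of size at least $k$ with $\|F_{\mu_{w_k}}-F_{\mu_k}\|_\infty<1/k$
and $|f(w_k)-\bar f(\mu_k)|<1/k$. Then $w_k$ converges to $\mu$, so
$\bar f(\mu_k)\to\bar f(\mu)$. The second claim now follows by compactness.
\end{proof}

\subsection{Pipe dreams}

We draw $[M]^2$ in matrix coordinates and attach the letter $s_{i+j-1}\in S_{2M}$ to the
\emph{cell} $(i,j)$. The \emph{word} of a set $E\subset[M]^2$ lists the letters of its cells in
increasing order of $i-j$; tied letters commute. For $w\in S_{2M}$ let $\RP_M(w)$ be the set of
$D\subset[M]^2$ whose word is in $\cR(w)$. When $w\in S_M$, these are the usual \emph{reduced pipe
dreams} of $w$, and there are $\Upsilon_w$ of them.

Let $1^c\times w$ be the permutation that fixes $[c]$ and sends $c+i\mapsto c+w(i)$. Macdonald's
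identity \cite[(6.11)]{Mac} states that
\begin{equation}\label{mac-eq}
\Upsilon_{1^c\times w}=\frac1{\ell!}\sum_{(s_{a_1},\dots,s_{a_\ell})\in\cR(w)}(c+a_1)\cdots(c+a_\ell),
\qquad\text{where }\ell=\ell(w).
\end{equation}

An \emph{antidiagonal} is a sequence of cells in which each is strictly southwest of the one before.
Let $\ad(X)$ be the largest size of an antidiagonal in a set $X$. For $p,q\in[2M]$ with $|p-q|\le M$,
and with $x_+=\max(x,0)$, define
\begin{align*}
B_{pq}&=\{(i,j)\in[M]^2: q-M<i\le p\text{ and }p-M<j\le q\},\\
\bar r_w(p,q)&=r_w(p,q)-(p-M)_+-(q-M)_+.
\end{align*}
Let $Z=(z_{ij})$ be a generic $M\times M$ matrix. Let $I_w$ be the ideal generated by the minors of
size $\bar r_w(p,q)+1$ in the rectangle $B_{pq}$ of $Z$, for all $p$ and $q$. This is the
Kazhdan--Lusztig ideal imposing the rank conditions of $w$ on the northwest submatrices of
$\left(\begin{smallmatrix}Z&I\\I&0\end{smallmatrix}\right)$.

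\begin{theorem}[Knutson and Miller \cite{KM}; Woo and Yong \cite{WY}]\label{gb-thm}
Suppose $\RP_M(w)\ne\varnothing$.
\begin{enumerate}
\item[(a)] The ideal $I_w$ is prime of codimension $\ell(w)$.
\item[(b)] The given minors form a Gr\"obner basis for a term order in which the leading term of each
minor of $Z$ is its antidiagonal term.
\item[(c)] A monomial is standard if and only if its support is disjoint from some $D\in\RP_M(w)$.
\end{enumerate}
\end{theorem}

We record two consequences. If $w\in S_M$ then only the conditions with $p,q\le M$ are needed, so
\begin{equation}\label{km-eq}
E\text{ contains an element of }\RP_M(w)\iff\ad([p]\times[q]\setminus E)\le r_w(p,q)
\text{ for all }p,q\in[M].
\end{equation}
Next, the Bruhat-minimal permutation satisfying one rank condition has an ideal generated by the minors
of one rectangle. Applying the theorem to these permutations shows that
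\begin{equation}\label{dem-eq}
\bar r_x(p,q)=\ad(B_{pq}\setminus E)\qquad\text{if the word of $E$ has Demazure product }x.
\end{equation}

\section{Rescaling}\label{rescale-sect}

We first show that sets which nearly satisfy the conditions in \eqref{km-eq} are not much more numerous
than reduced pipe dreams.

\begin{lemma}\label{repair-lem}
Let $0<\eps<\frac12$, $m\ge1/\eps$, and $w\in S_m$. Suppose $\cE$ is a family of sets $E\subset[m]^2$
satisfying
\[
|E|\le\ell(w)+\eps m^2\quad\text{and}\quad
\ad([p]\times[q]\setminus E)\le r_w(p,q)+\eps m\quad\text{for all }p,q\in[m].
\]
Then $\log|\cE|\le\log\Upsilon_w+\varphi(\eps)m^2$.
\end{lemma}

\begin{proof}
Let $s=\lceil\eps m\rceil$. Translate $E$ by $(s,s)$ and add every cell in the first $s$ rows or first
$s$ columns of $[m+s]^2$. Since $r_{1^s\times w}(p+s,q+s)=r_w(p,q)+s$, the resulting set contains a
reduced pipe dream for $1^s\times w$ by \eqref{km-eq}. It has $O(\eps m^2)$ other cells, and it
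determines $E$. Hence $\log|\cE|\le\log\Upsilon_{1^s\times w}+\varphi(\eps)m^2$.

We claim that a reduced word in $S_m$ has at most $jm$ letters $s_k$ with $k\le j$. In the wiring diagram,
the letter $s_k$ moves a wire from position $k+1$ to position $k$, past a wire with a smaller label. For a
fixed wire, the number of wires with smaller label and smaller position never increases. It drops at each
such step, and it is less than $j$ after a step with $k\le j$. So each wire makes at most $j$ steps of this
kind, which proves the claim. By \eqref{mac-eq} it follows that
\[
\Upsilon_{1^s\times w}\le\Upsilon_w\prod_{j=1}^m\Big(1+\frac sj\Big)^m=\Upsilon_w\binom{m+s}s^m
\le\Upsilon_w\,e^{\varphi(\eps)m^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{rescale-prop}
Suppose $w_m\in S_m$ and $v_n\in S_n$ are sequences converging to the same permuton $\mu$, where $m$ and
$n$ run over arbitrary infinite sets. Then
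\[
\liminf_n n^{-2}\log\Upsilon_{v_n}\ge\limsup_m m^{-2}\log\Upsilon_{w_m}.
\]
\end{proposition}

\begin{proof}
Pass to a subsequence along which $m^{-2}\log\Upsilon_{w_m}$ tends to its limit superior. Appending fixed
points to a permutation does not change $\Upsilon$. After appending $o(m)$ of them, we may assume that each
positive integer divides all but finitely many $m$. Fix a small $\eta>0$ with $1/\eta\in\mathbb Z$.

\medskip\noindent\emph{Height functions.}
Use the lattice points $(i,j)\in\{0,\dots,m\}^2$ as corners of cells, so that the cell $(i,j)$ has northeast
corner $(i-1,j)$ and southwest corner $(i,j-1)$. For $D\in\RP_m(w_m)$ and $u\in\{\eta,2\eta,\dots,1\}$ define
\[
h^D_u(i,j)=\ad\big(\{(a,b):a\le i,\ j<b\le um\}\setminus D\big).
\]
This function is $1$-Lipschitz in each coordinate and weakly increases to the south and west. It has
$h_u^D(p,0)\le r_{w_m}(p,um)$ by \eqref{km-eq}. Suppose an antidiagonal $\gamma$ avoids $D$ and lies in the
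first $um$ columns. Let $P$ be the northeast corner of its first cell and $P'$ the southwest corner of its last
cell. Concatenating antidiagonals shows that
\begin{equation}\label{calib-eq}
|\gamma|\le h_u^D(P')-h_u^D(P).
\end{equation}

Sort the pipe dreams by the values of all $h_u^D$ on a grid of mesh $\lceil\sqrt m\rceil$. There are
$e^{O(m\log m)}$ classes, so some class $\cD_m$ has $\log|\cD_m|=\log\Upsilon_{w_m}-o(m^2)$. Along a
subsequence, the functions $\frac1mh_u^D(mx,my)$ converge, uniformly in $(x,y)$ and in $D\in\cD_m$, to Lipschitz
functions $g_u\ge0$. These weakly increase to the south and west and satisfy $g_u(x,0)\le F_\mu(x,u)$.

Divide $[0,1]^2$ into $J^2$ equal square \emph{boxes}, where $J$ is a multiple of $1/\eta$. Call a box
\emph{flat} if each $g_u$ is within $\eta/J$ of an affine function on that box which weakly increases to the
south and west. Lipschitz functions are differentiable almost everywhere, so we can fix $J$ such that all but
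$\eta J^2$ boxes are flat. Divide $[m]^2$ into the corresponding boxes of side $L=m/J$. At the cost of a factor
polynomial in $m$, shrink $\cD_m$ so that $|D\cap B|$ is independent of $D\in\cD_m$ for each box $B$.

Now fix $m$ so large that $|\ell(w_m)/m^2-\mathrm{inv}(\mu)|<\eta/2$, that
$\log|\cD_m|\ge\log\Upsilon_{w_m}-\eta m^2$, and that each $h_u^D$ is within $\eta L$ of the rescaled function
$mg_u(\cdot/m)$.

\medskip\noindent\emph{The construction.}
Let $k=\lceil n/m\rceil$ and view $v_n$ as an element of $S_{km}$. Divide $[km]^2$ into $J^2$ boxes of side $kL$,
one for each box $B$ of $[m]^2$. If $B$ is flat, divide its large box into $k^2$ \emph{tiles} of side $L$, and place
in each tile an arbitrary member of $\{D\cap B:D\in\cD_m\}$. If $B$ is not flat, take all cells of the large box.
Let $\cE$ be the family of sets obtained in this way. A pipe dream is determined by its intersections with the
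boxes, so
\begin{equation}\label{count-eq}
|\cE|\ge\big(2^{-\eta m^2}|\cD_m|\big)^{k^2}.
\end{equation}
For large $n$, each $E\in\cE$ has $|E|\le k^2\ell(w_m)+\eta(km)^2\le\ell(v_n)+2\eta(km)^2$.

Let $\gamma$ be an antidiagonal in $[p]\times[q]\setminus E$, and let $u$ be the least multiple of $\eta$ with
$q\le ukm$. Then $\gamma$ meets at most $2J$ large boxes. All of them are flat and lie within the first $ukm$
columns. Consider one such box, and let $\lambda$ be the linear part of the affine approximation to $g_u$ there.
By \eqref{calib-eq}, a segment of $\gamma$ that lies in one tile and runs from a corner $P$ to a corner $P'$ has at
most $\lambda(P'-P)+4\eta L$ cells. The antidiagonal meets at most $2k$ tiles of the box, and $\lambda\ge0$ on the
displacements between consecutive segments. So if the part of $\gamma$ in the whole box runs from $P$ to $P'$, then
its size is at most
\[
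\lambda(P'-P)+8k\eta L\le km\Big(g_u\big(\tfrac{P'}{km}\big)-g_u\big(\tfrac P{km}\big)\Big)+10k\eta L.
\]
Summing over the boxes and using the monotonicity of $g_u$ gives, for large $n$,
\[
|\gamma|\le km\,F_\mu\big(\tfrac p{km},u\big)+20\eta km\le r_{v_n}(p,q)+22\eta km.
\]
Lemma~\ref{repair-lem} therefore applies to $\cE$ with $\eps=22\eta$. Together with \eqref{count-eq}, it shows that
$\liminf_nn^{-2}\log\Upsilon_{v_n}\ge m^{-2}\log\Upsilon_{w_m}-\varphi(\eta)$. Let $m\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{schub-thm} and Theorem~\ref{main-thm}(a)]
We have $1\le\Upsilon_w\le2^{n^2}$ for $w\in S_n$. Proposition~\ref{rescale-prop} shows that
$n^{-2}\log\Upsilon_w$ satisfies the hypothesis of Lemma~\ref{unif-lem}. This proves Theorem~\ref{schub-thm}.

Let $K$ be a positive integer and let $w\in S_n$ have length $\ell$. By \eqref{mac-eq},
\[
\log|\cR(w)|-\ell\log n=\log\Upsilon_{1^{Kn}\times w}+\log\frac{\ell!}{(Kn^2)^\ell}+O(n^2/K).
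\]
Suppose $w$ runs through a sequence converging to $\mu$. Then $1^{Kn}\times w$ converges to a permuton depending only
on $\mu$ and $K$, and $\ell/n^2\to\mathrm{inv}(\mu)$. After division by $n^2$, the first two terms on the right thus
have limits depending only on $\mu$ and $K$. As $K$ is arbitrary, $n^{-2}(\log|\cR(w)|-\ell\log n)$ has a limit
$\Psi(\mu)$. Now apply Lemma~\ref{unif-lem}.
\end{proof}

\section{Hybrid antidiagonals}\label{hybrid-sect}

An antidiagonal in $B_{pq}$ that avoids a pipe dream for $w$ has at most $\bar r_w(p,q)$ cells. In this section we show
that the same bound nearly holds for antidiagonals assembled from \emph{different} pipe dreams, if these are typical and
each piece has many disjoint alternatives. The use of the Brunn--Minkowski inequality to prove concentration is
classical \cite{GM}. The algebraic form that we need goes back to Okounkov \cite{Oko}; see also \cite{KK,LM}.

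\begin{lemma}\label{bm-lem}
Let $\cO$ be a finitely generated $\mathbb C$-algebra that is a domain of dimension $d\ge1$, and let $j\ge1$. There is a
finite-dimensional subspace $U\subset\cO$ such that
\[
\dim(V_1\cdots V_jU)\ge j^d\,(\dim V_1\cdots\dim V_j)^{1/j}
\]
for all finite-dimensional subspaces $V_1,\dots,V_j\subset\cO$.
\end{lemma}

\begin{proof}
Choose local parameters $y_1,\dots,y_d\in\cO$ at a smooth point, so that $\cO\subset\mathbb C[[y_1,\dots,y_d]]$. Let
$\nu(f)$ be the lexicographically least exponent in $f\ne0$. Then $\nu(fg)=\nu(f)+\nu(g)$, and $\nu$ takes exactly
$\dim V$ values on a finite-dimensional subspace $V$. Let $U$ be spanned by the monomials with exponents in
$\{0,\dots,j-1\}^d$. The set $X_i=\nu(V_i\setminus0)+[0,1]^d$ has volume $\dim V_i$. The sum $X_1+\dots+X_j$ is a union of
unit cubes based at values of $\nu$ on $V_1\cdots V_jU$. If no $V_i$ is zero, then the Brunn--Minkowski inequality bounds
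its volume below by $\big(\sum_i(\dim V_i)^{1/d}\big)^d$. The result follows from the inequality of arithmetic and
geometric means.
\end{proof}

Fix $w\in S_{2M}$ with $\RP_M(w)\ne\varnothing$ and $\ell(w)<M^2$. Fix also a divisor $H$ of $M$ and a number
$0<\theta\le1$. Divide $[M]^2$ into $H^2$ equal squares. A \emph{grid rectangle} is a nonempty rectangle that is a union
of these squares, and a \emph{grid point} is a pair $(a,b)$ of multiples of $M/H$ with $0<a,b<M$. Give the cell $(i,j)$
the weight
\[
\omega_{ij}=1-\theta\,\xi_i\xi_j,\qquad\text{where }
\xi_i=\frac1H\Big(\Big\lceil\frac{iH}M\Big\rceil-\frac{H+1}2\Big).
\]
Then $|\omega_{ij}-1|\le\theta/4$. Let $\PP$ be the probability measure on $\RP_M(w)$ with $\PP(D)$ proportional to
$\prod_{c\in D}\omega_c$.

Let $\cO=\mathbb C[Z]/I_w$. Define the \emph{weight} of a monomial $z^x$ to be $\omega\cdot x$, and let $\cO_{\le t}$ be
the span in $\cO$ of the monomials of weight at most $t$. Say that $(i,j)$ is \emph{northwest} of a grid point $(a,b)$ if
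$i\le a$ and $j\le b$, and \emph{southeast} of it if $i>a$ and $j>b$. Taking mixed differences shows that there are numbers
$\alpha_i,\beta_j$ with
\begin{equation}\label{omega-eq}
\omega_{ij}=\alpha_i+\beta_j-\frac\theta{H^2}\,\big|\{\text{grid points of which $(i,j)$ is northwest}\}\big|.
\end{equation}
Among the terms of a minor, the antidiagonal has the fewest variables northwest of any grid point. Theorem~\ref{gb-thm}(b)
therefore gives the following property.
\begin{enumerate}
\item[$(*)$] In $\cO$, every monomial is a linear combination of standard monomials that have the same row and column degrees,
and at least as many variables northwest of each grid point.
\end{enumerate}
In particular, the standard monomials of weight at most $t$ form a basis of $\cO_{\le t}$.

Fix $(p,q)$ and put $r=\bar r_w(p,q)$. Let $B_1,\dots,B_j\subset B_{pq}$ be grid rectangles, each strictly southwest of the
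one before. For an antidiagonal $\gamma$, write $z^\gamma$ for its monomial, $\omega(\gamma)$ for the weight of $z^\gamma$,
and $\Delta_\gamma$ for the minor of $Z$ on its rows and columns.

\begin{lemma}\label{drop-lem}
Let $\gamma_i\subset B_i$ be antidiagonals and let $e=\sum_i|\gamma_i|-r$. Then
$\Delta_{\gamma_1}\cdots\Delta_{\gamma_j}\in\cO_{\le t}$ for $t=\sum_i\omega(\gamma_i)-\theta e/(2H^2)$.
\end{lemma}

\begin{proof}
Call the southwest corners of $B_1,\dots,B_{j-1}$ the \emph{cuts}; these are distinct grid points. For a monomial, let $\kappa$
be the number of pairs consisting of a cut and a variable northwest of it, counted with multiplicity. Let $F^k\subset\cO$ be
spanned by the monomials with $\kappa\ge k$. We claim that if $f_i$ is any minor of size $t_i\ge0$ in $B_i$, then
\begin{equation}\label{claim-eq}
f_1\cdots f_j\in F^{(t_1+\dots+t_j-r)/2}.
\end{equation}
This is trivial if $\sum t_i\le r$, and otherwise we use induction on $\sum t_i$. The minor on all of the rows and columns of
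$f_1,\dots,f_j$ lies in $B_{pq}$ and has size greater than $r$, so it vanishes in $\cO$. Group its terms according to the set of
entries that they use outside $B_1\cup\dots\cup B_j$. The empty set contributes $\pm f_1\cdots f_j$. A set of $k>0$ entries
contributes their product, times a product of minors in $B_1,\dots,B_j$ of total size $\sum t_i-k$.

Each of the $k$ entries is northwest or southeast of some cut. In any one term, equally many entries are northwest and southeast of
a given cut. Hence the product of the $k$ entries has $\kappa\ge k/2$. By induction the whole contribution lies in
$F^{k/2+(\sum t_i-k-r)/2}$, and \eqref{claim-eq} follows.

Now expand $\prod_i\Delta_{\gamma_i}$ in standard monomials and compare these with $\prod_iz^{\gamma_i}$. By $(*)$, each has the same
row and column degrees and at least as many variables northwest of every grid point. By \eqref{claim-eq} and $(*)$, each has
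$\kappa\ge e/2$, whereas $\prod_iz^{\gamma_i}$ has $\kappa=0$. The lemma follows from \eqref{omega-eq}.
\end{proof}

\begin{theorem}\label{hybrid-thm}
Let $\delta>0$, and let $b\ge1$ and $t_1,\dots,t_j\ge0$ be integers with $\sum_it_i\ge r+\delta M$. Suppose
$A_1,\dots,A_j\subset\RP_M(w)$ are such that, for each $D\in A_i$, the set $B_i\setminus D$ contains $b$ pairwise disjoint
antidiagonals of size $t_i$. Then
\[
\PP(A_1)\cdots\PP(A_j)\le2^j\exp\Big(-\frac{\theta\delta^2\,bM}{128\,jH^2}\Big).
\]
\end{theorem}

\begin{proof}
We may assume that each $A_i$ is nonempty. Let $d=M^2-\ell(w)$ and $\mathcal Z=\sum_{D}\prod_{c\notin D}\omega_c^{-1}$, where $D$ ranges
over $\RP_M(w)$. We introduce a parameter $X$ that tends to infinity while everything else stays fixed. By Theorem~\ref{gb-thm}(c),
\begin{equation}\label{hilb-eq}
\dim\cO_{\le Xt+O(1)}=(1+o(1))\,(Xt)^d\,\mathcal Z/d!\qquad\text{for }t>0.
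\end{equation}

Let $\eta=\delta/(16j)$. For $D\in A_i$, fix $b$ antidiagonals as in the hypothesis. Let $\Sigma_D$ be the simplex of positive vectors
$y=(y_c)_{c\notin D}$ with $\omega\cdot y\le d$. Its volume is $\PP(D)\,d^d\mathcal Z/d!$. For a uniformly random $y\in\Sigma_D$, the
probability that $y_c<\eta$ is at most $\omega_c\eta\le2\eta$. An antidiagonal has at most $M$ cells, so by Markov's inequality it has more
than $8\eta M$ such cells with probability at most $\frac14$.

Call $y$ \emph{good} if at least $b'=\lceil b/2\rceil$ of the fixed antidiagonals have at most $8\eta M$ cells with $y_c<\eta$. By Markov's
inequality again, the good vectors fill at least half of $\Sigma_D$. They form a finite union of polytopes.

Suppose $x$ is an integer vector and $x/X$ is good. Choose $b'$ antidiagonals witnessing this, and remove from them the cells with
$x_c<\eta X$. This leaves disjoint antidiagonals $\gamma^1,\dots,\gamma^{b'}$ in $B_i$, each of size at least $t_i-8\eta M$. Define
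\[
f_x=z^x\prod_{k=1}^{b'}\big(\Delta_{\gamma^k}/z^{\gamma^k}\big)^{\lfloor\eta X\rfloor}.
\]
This is a polynomial whose leading monomial is the standard monomial $z^x$. Distinct pairs $(D,x)$ give distinct leading monomials, so the
elements $f_x$ are linearly independent in $\cO$. Their span $V_i$, taken over all $D\in A_i$ and all such $x$, therefore satisfies
\begin{equation}\label{V-eq}
\dim V_i\ge(1+o(1))\,\tfrac12\,\PP(A_i)\,(Xd)^d\,\mathcal Z/d!.
\end{equation}

Consider a product $f_{x_1}\cdots f_{x_j}$ with $f_{x_i}\in V_i$. Its minors can be arranged in $b'\lfloor\eta X\rfloor$ groups, each containing
one minor from every $B_i$. In each group the total size is at least $r+\delta M-8j\eta M=r+\delta M/2$. Applying Lemma~\ref{drop-lem} to every
group shows that
\[
V_1\cdots V_j\subset\cO_{\le X(jd-\Gamma)+O(1)},\qquad\text{where }
\Gamma=\frac b2\cdot\eta\cdot\frac{\theta\delta M}{4H^2}=\frac{\theta\delta^2\,bM}{128\,jH^2}.
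\]
Multiplying by the fixed space $U$ of Lemma~\ref{bm-lem} changes only the $O(1)$ term. That lemma, with \eqref{hilb-eq} and \eqref{V-eq}, now gives
$\Gamma<jd$ and
\[
(jd-\Gamma)^d\ge(jd)^d\prod_i\big(\tfrac12\PP(A_i)\big)^{1/j}.
\]
Hence $\prod_i\PP(A_i)\le2^j(1-\Gamma/jd)^{jd}\le2^je^{-\Gamma}$.
\end{proof}

\section{Folding}\label{fold-sect}

Let $N$ be even and let $w\in S_N$. In this section, $\ell$ is the length of $w$ in $S_N$ and $\cR^A(w)$ is its set of reduced words in $S_N$.
The square $[M]^2$ has the two commuting reflections
\[
\tau(i,j)=(j,i)\qquad\text{and}\qquad\sigma(i,j)=(M+1-j,\,M+1-i).
\]
We treat the following three cases together.
\begin{center}
\begin{tabular}{llll}
Hypothesis & Set of words $\cW$ & Parameter $n$ & Group $G$\\ \hline
$w=w^{-1}$ & $\iR(w)$ in $S_N$ & $N$ & $\langle\tau\rangle$\\
$w\in C_{N/2}$ & $\cR(w)$ in $C_{N/2}$ & $N/2$ & $\langle\sigma\rangle$\\
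$w=w^{-1}\in C_{N/2}$ & $\iR(w)$ in $C_{N/2}$ & $N/2$ & $\langle\sigma,\tau\rangle$
\end{tabular}
\end{center}
The words in $\cW$ have length $L_0=\ell/|G|+O(N)$. Define
\[
\psi=\log|\cW|-L_0\log n\qquad\text{and}\qquad\psi^A=\log|\cR^A(w)|-\ell\log N.
\]
We will show that $\psi=\psi^A/|G|+o(N^2)$. One inequality is elementary.

\begin{proposition}\label{upper-prop}
In each case, $\psi\le\psi^A/|G|+O(N\log N)$.
\end{proposition}

\begin{proof}
First suppose $w$ is an involution in $W=S_N$ or $W=C_{N/2}$. The set $\iR(w)$ is a union of sets $\cR(v)$ with $v^{-1}\circ v=w$, and one of these has
size at least $|\iR(w)|/|W|$. For $\mathbf a,\mathbf b\in\cR(v)$, the reversal of $\mathbf a$ followed by $\mathbf b$ has Demazure product $w$. It is
therefore obtained from a reduced word for $w$ in $W$ by inserting at most $N$ letters. Hence $|\iR(w)|^2\le|\cR(w)|\,e^{O(N\log N)}$ in $W$.

Next suppose $w\in C_n$ has length $\ell_C$ in $C_n$, and relabel the positions as $\pm1,\dots,\pm n$. Attach increasing times in $(0,1)$ to the letters of
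a reduced word. The set of such \emph{timed words} has volume $|\cR(w)|/\ell_C!$. The \emph{record} of a timed word consists of the times of its $\ell_0$
letters $t_0$, together with the order in which wires pass from position $1$ to position $-1$. The set of these wires depends only on $w$, so the space of
records has volume $\ell_0!\cdot\frac1{\ell_0!}=1$.

Given two timed words with the same record, act on the positive positions as the first does, act on the negative positions as the second does, and exchange
positions $\pm1$ at the recorded times. By induction on time, the positive positions then hold the same wires as in the first word, and the negative positions
hold the same wires as in the second. We obtain a timed word in $S_N$ with product $w$ and length $2\ell_C-\ell_0=\ell$, which is therefore reduced. This map is
defined almost everywhere, is injective, and preserves volume. The Cauchy--Schwarz inequality over records gives
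\begin{equation}\label{cs-eq}
|\cR^A(w)|/\ell!\ge\big(|\cR(w)|/\ell_C!\big)^2.
\end{equation}
Since $\ell!/\ell_C!^2=2^\ell e^{O(N\log N)}$, this proves the second case. The first paragraph proves the first case and reduces the third case to the second.
\end{proof}

\begin{theorem}\label{lower-thm}
In each case, $\psi\ge\psi^A/|G|-o(N^2)$ uniformly in $w$.
\end{theorem}

\begin{proof}
Fix $0<\eps<1$ and put $\theta=\eps$. Choose an integer $K\ge3/\eps$ that is large enough for Step~1 below. Then choose a small $\zeta>0$, an integer
$J\ge1/\zeta$, and a multiple $H$ of $J$ with $8J/H\le\zeta$. The functions $\varphi(\zeta)$ may depend on $K$, but the constants in $O(\cdot)$ are absolute.
We always assume that $N$ is large in terms of these choices.

Let $M$ be the least multiple of $H$ with $M\ge KN$, and let $b=\lceil\zeta M/H^4\rceil$. Regard $w$ as an element of $S_{2M}$ acting on the middle $N$
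positions. This is compatible with the usual inclusion $C_n\subset C_M$. Write $\RP=\RP_M(w)$ and define $\PP$ as in Section~\ref{hybrid-sect}. The map $\tau$
reverses words, and $\sigma$ replaces each letter $s_k$ by $s_{2M-k}$. Hence $G$ preserves $\RP$. It also preserves $\omega$, $\PP$, grid rectangles, and
antidiagonals.

Translating a reduced pipe dream of $1^{M-3N/2}\times w$ by $(\frac N2,\frac N2)$ gives an element of $\RP$. By \eqref{mac-eq} and Lemma~\ref{many-lem},
\begin{equation}\label{RP-eq}
|\RP|\ge|\cR^A(w)|\,(M-2N)^\ell/\ell!\ge(K-2)^\ell.
\end{equation}

\medskip\noindent\emph{Step 1: a large family of similar pipe dreams.}
Call a cell of a set \emph{crowded} if it shares a side with another cell of the set. Every $D\in\RP$ lies in a fixed strip of at most $MN\le(K+1)N^2$ cells. If
$D$ has more than $\eps N^2$ crowded cells, then it has at most $\ell-\eps N^2/2$ connected components. We can specify $D$ by choosing one cell in each component,
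and then listing in a search order which neighbors of each cell are present. Since $\binom{MN}k\le(K+1)^ke^{N^2}$, the number of such $D$ is at most
\[
N^2\,(K+1)^{\ell-\eps N^2/2}\,e^{N^2}\,16^\ell.
\]
The density of $\PP$ with respect to the uniform measure is at most $e^{\theta\ell}$. By \eqref{RP-eq}, these $D$ have total probability at most $\frac12$ if $K$ is
large enough in terms of $\eps$.

For a grid rectangle $B$, let $t_D(B)$ be the largest $t\ge0$ such that $B\setminus D$ contains $b$ pairwise disjoint antidiagonals of size $t$. There are at most
$H^4$ grid rectangles. So we can choose $A\subset\RP$ on which the function $t_D$ is constant, whose members have at most $\eps N^2$ crowded cells, and which satisfies
\begin{equation}\label{A-eq}
\PP(A)\ge\tfrac12(M+1)^{-H^4},\qquad\text{and hence}\qquad\log|A|\ge\log|\RP|-\eps N^2.
\end{equation}
Each translate $gA$ with $g\in G$ has the same properties.

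A maximal family of disjoint antidiagonals of size $t_D(B)+1$ in $B\setminus D$ has fewer than $b$ members, and its union meets every such antidiagonal. Choose one
family for each $B$, and let $D^+$ be the union of $D$ with all of their members. Then
\begin{equation}\label{block-eq}
|D^+\setminus D|\le H^4bM\le2\zeta M^2\qquad\text{and}\qquad\ad(B\setminus D^+)\le t_D(B)\text{ for all grid rectangles }B.
\end{equation}

\medskip\noindent\emph{Step 2: symmetrization.}
Divide $[M]^2$ into $J^2$ equal \emph{boxes}. Call a box \emph{axial} if it is fixed by an element of $G\cap\{\sigma,\tau\}$. The axial boxes contain at most
$2\zeta M^2$ cells. Let $\overline\Omega$ be the set of cells $(i,j)$ that satisfy $i\ge j$ if $\tau\in G$ and satisfy $i+j\ge M+1$ if $\sigma\in G$. Let $\Omega$ be the
union of the non-axial boxes in $\overline\Omega$. The translates $g\Omega$ are disjoint and cover all non-axial boxes. For $D$ in any translate $A'$ of $A$, define the
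$G$-invariant set
\[
E(D)=(\text{all axial boxes})\cup\bigcup_{g\in G}g(D^+\cap\Omega).
\]
We claim that $\ad(B_{pq}\setminus E(D))\le\bar r_w(p,q)+2\zeta M$ whenever $|p-q|\le M$.

An antidiagonal $\gamma$ in $B_{pq}\setminus E(D)$ meets at most $2J$ boxes, none of them axial. Consider its segment in one box, and take the largest grid rectangle inside
the bounding rectangle of the segment, if there is one. All but $4M/H$ cells of the segment lie in this grid rectangle. In this way we obtain grid rectangles
$B_1,\dots,B_j\subset B_{pq}$ with $j\le2J$, each strictly southwest of the one before, that contain all but $\zeta M$ cells of $\gamma$. Write $B_i\subset g_i\Omega$. By
\eqref{block-eq},
\[
|\gamma\cap B_i|\le t_D(g_i^{-1}B_i)=t_{g_iD}(B_i)=:t_i.
\]
Suppose $\sum t_i\ge\bar r_w(p,q)+\zeta M$. Theorem~\ref{hybrid-thm} then applies with $A_i=g_iA'$ and $\delta=\zeta$. It gives $\PP(A)^j\le2^je^{-\rho M^2}$, where
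$\rho>0$ depends only on $\theta,\zeta,J,H$. This contradicts \eqref{A-eq}, and the claim follows.

Let $s=\lceil2\zeta M\rceil$ and let $x$ be the Demazure product of the word of $E(D)$. By the claim and \eqref{dem-eq},
\begin{equation}\label{near-eq}
r_x\le r_w+s.
\end{equation}
(When $|p-q|>M$ this holds because $r_w(p,q)=\min(p,q)$.)

\medskip\noindent\emph{Step 3: counting the symmetrized sets.}
By \eqref{near-eq} and Lemma~\ref{pad-lem}(a), we have $|E(D)|\ge\ell-4sM$. Thus $|D\cap\Omega|\ge\ell/|G|-O(\zeta M^2)$. This applies to all translates of $D$, while
$\sum_{g\in G}|gD\cap\Omega|\le\ell$. Therefore
\[
|D\cap\Omega|=\ell/|G|+O(\zeta M^2).
\]
A pipe dream is determined by its intersections with the sets $g\Omega$ and with the axial boxes. After replacing $A$ by a translate, we may therefore assume that
$D\cap\Omega$ takes at least $(2^{-2\zeta M^2}|A|)^{1/|G|}$ values for $D\in A$. The set $E(D)\cap\overline\Omega$ is obtained from $D\cap\Omega$ by adding $O(\zeta M^2)$
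cells. Hence there is a family $\cE$ of sets of the form $E(D)\cap\overline\Omega$, all of the same size $L=\ell/|G|+O(\zeta M^2)$, with
\begin{equation}\label{E-eq}
\log|\cE|\ge\frac1{|G|}\log|A|-\varphi(\zeta)N^2.
\end{equation}
Each set in $\cE$ has at most $\eps N^2+O(\zeta M^2)$ crowded cells.

\medskip\noindent\emph{Step 4: from sets to words.}
Let $W=C_M$ if $\sigma\in G$ and $W=S_{2M}$ otherwise. When $\sigma\in G$, we read the cell $(i,j)\in\overline\Omega$ as the letter $t_{i+j-M-1}$. Each set in $\cE$ then has
a word in $W$. If this word has Demazure product $y$, then the element $x$ in \eqref{near-eq} equals $y^{-1}\circ y$ when $\tau\in G$, and equals $y$ otherwise.

Assign to each cell $(i,j)$ of the set a time $\frac{i-j}2+u$, where $|u|<\frac14$ if the cell is crowded and $|u|<\frac12$ if it is not. Cells whose letters are equal or do
not commute keep their relative order. Reading the letters in order of time therefore gives a word with the same Demazure product $y$. The letters and times together determine
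the set. All times lie in an interval of length $T$, where $T=(M+1)/2$ if $\tau\in G$ and $T=M$ otherwise. In every case
\[
Tn=MN/|G|+O(N).
\]
A single word accounts for volume at most $T^L/L!$ in the space of timed words. We thus obtain at least
\[
|\cE|\;2^{-\eps N^2-O(\zeta M^2)}\;L!/T^L
\]
distinct words $\mathbf a$.

Let $c\in W$ be the element of Lemma~\ref{pad-lem} for $m=2M$, and put $k=\ell(c)=O(\zeta M^2)$. For each of our words $\mathbf a$ and each $\mathbf c\in\cR(c)$, the word
$\mathbf{ac}$ has a subword in $\cW$. Its length is $L_1=L+k=L_0+O(\zeta M^2)$. A given word in $\cW$ is a subword of at most $\binom{L_1}{L_0}(2M)^{L_1-L_0}$ words of length
$L_1$. Bounding $|\cR(c)|$ by Lemma~\ref{many-lem} and dividing by $n^{L_1}$, we get
\[
\frac{|\cW|}{n^{L_0}}\binom{L_1}{L_0}\Big(\frac{2M}n\Big)^{L_1-L_0}\ \ge\
|\cE|\;2^{-\eps N^2-O(\zeta M^2)}\;\frac{L!}{(Tn)^L}\cdot\frac{k!}{(2Mn)^k}.
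\]
The binomial coefficient, the power of $2M/n$, and the last factor on the right each have logarithm of absolute value at most $\varphi(\zeta)N^2$. By Stirling's formula,
\[
\log\frac{L!}{(Tn)^L}\ge\frac\ell{|G|}\log\frac\ell{eMN}-\varphi(\zeta)N^2,
\]
with the convention $0\log0=0$. On the other hand, \eqref{RP-eq} and $K\ge3/\eps$ give
\[
\log|\RP|\ge\psi^A-\ell\log\frac\ell{eMN}-O(\eps N^2).
\]
Combining these estimates with \eqref{A-eq} and \eqref{E-eq} yields
\[
\psi\ge\psi^A/|G|-O(\eps N^2)-\varphi(\zeta)N^2.
\]
None of the error terms depends on $w$. Let $N\to\infty$, then $\zeta\to0$, and finally $\eps\to0$.
\end{proof}

\begin{theorem*}[Theorem~\ref{main-thm}]
The formulas (a)--(d) all hold with the same continuous function $\Psi$.
\end{theorem*}

\begin{proof}
Part (a) was proved in Section~\ref{rescale-sect}. It says that $\psi^A=N^2\Psi(\mu_w)+o(N^2)$. By Proposition~\ref{upper-prop} and Theorem~\ref{lower-thm},
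\[
\psi=\frac{N^2}{|G|}\Psi(\mu_w)+o(N^2).
\]
In our three cases $N^2/|G|$ equals $\frac12n^2$, $2n^2$, and $n^2$. This proves (c) and (d), and proves (b) for even $n$. For odd $n$, append a fixed point and use the uniform
continuity of $\Psi$.
\end{proof}

\section{Future directions}

\subsection{Values}

Our arguments do not give a closed formula for $\Phi$ or $\Psi$, and they do not evaluate the constant in Corollary~\ref{stanley-cor}. By Theorem~\ref{schub-thm}, that constant
equals the one found for layered permutations in \cite{MPP} if and only if $\Phi$ attains its maximum at a limit of layered permutations. The theorem also shows that if $w\in S_n$ is
sampled with probability proportional to $\Upsilon_w$, as in \cite{APP}, then $\mu_w$ satisfies a large deviation principle with speed $n^2$ and rate function $\max\Phi-\Phi$.

\subsection{Error terms}

The error in Proposition~\ref{upper-prop} is $O(N\log N)$, and \eqref{cs-eq} is an exact inequality. The opposite bound in Theorem~\ref{lower-thm} is much less precise. Does it also
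hold with error $O(N\log N)$? A proof by Stanley symmetric functions would be a natural extension of \cite{MP}.

\subsection{Limit shapes}

Dauvergne \cite{Dau} determined the scaling limit of the wiring diagram of a uniformly random reduced word for $w_n^A$. The weights in Section~\ref{hybrid-sect} are not uniform, and
Theorem~\ref{hybrid-thm} gives no information when $\theta=0$. This is harmless for enumeration, but it means that we have not shown that uniformly random reduced words of an arbitrary
permutation have a unique limit shape.

\end{document}
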